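\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}{Problem}

\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\cP}{\mathcal{P}}

\title{Counting Progression-Free Subsets of Arbitrary Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morris, Ortega and Ru\'e~\cite{MOR} proved that $\{1,\ldots,n\}$ has $2^{O(r_k(n))}$ subsets with no $k$-term arithmetic progression, where $r_k(n)$ is the size of the largest such subset. We show that the interval can be replaced by any set at all. If $\N_k(X)$ is the number of subsets of a finite set $X\sub\Z$ with no $k$-term progression and $r_k(X)$ is the size of the largest one, then
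\[2^{r_k(X)}\le \N_k(X)\le 2^{c\,r_k(X)},\]
where $c$ depends only on $k\ge3$. A more general theorem determines, for every $n$ and up to a constant in the exponent, the number of subsets of $[k]^n$ with no combinatorial line and the number of subsets of $[n]^d$ with no positive homothetic copy of a given pattern. The latter was known only for infinitely many $n$. We also prove that the largest progression-free subset of a $p$-random subset of $[n]$ has order $pn\cdot r_k(m)/m$, where $m=\lceil p^{k-1}n\rceil$. This is the optimal quantitative form of Szemer\'edi's theorem in random sets.
\end{abstract}

\section{Introduction}
Let $k\ge 3$. A set is \emph{$k$-AP-free} if it contains no arithmetic progression of $k$ distinct terms, or $k$-AP. For a finite non-empty set $X\sub \Z$, write $\N_k(X)$ for the number of $k$-AP-free subsets of $X$ and $r_k(X)$ for the largest size of such a subset. Put $r_k(n)=r_k([n])$, where $[n]=\{1,\ldots,n\}$. Since subsets of $k$-AP-free sets are $k$-AP-free,
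\begin{equation}\label{eq:trivial}
2^{r_k(X)}\le \N_k(X)\le \sum_{i\le r_k(X)}\binom{|X|}{i}\le \left(\frac{e|X|}{r_k(X)}\right)^{r_k(X)}.
\end{equation}
By Szemer\'edi's theorem~\cite{Sz}, the logarithms of the outer terms can differ by an unbounded factor.

Cameron and Erd\H{o}s~\cite{CE} asked whether $\N_k([n])=2^{(1+o(1))r_k(n)}$. A basic difficulty is that the order of magnitude of $r_k(n)$ is unknown. Nevertheless, Balogh, Liu and Sharifzadeh~\cite{BLS} used hypergraph containers to show $\N_k([n])=2^{O(r_k(n))}$ for infinitely many $n$, and Morris, Ortega and Ru\'e recently removed the restriction on $n$.

\begin{thm}[\cite{MOR}]\label{thm:MOR}
For each $k\ge 3$ there exists $c=c(k)$ such that $\N_k([n])\le 2^{c\,r_k(n)}$ for all $n$.
\end{thm}

They also obtained the exponent $(1+o(1))r_k(n)$ for infinitely many $n$ when $k\ge5$. Yang~\cite{Y} obtained it for all $k\ge 3$ along a set of $n$ of logarithmic density one.

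Every density theorem has a counting problem of this kind. The multidimensional Szemer\'edi theorem~\cite{FK1} concerns \emph{positive copies} of a finite set $P\sub\Z^d$, meaning sets $b+\lambda P$ with $b\in\R^d$ and $\lambda>0$. Let $r_P(n)$ be the largest size of a subset of $[n]^d$ with no positive copy of $P$. Extending work of Kim~\cite{K} on corners, Behague, Hyde, Morrison, Noel and Wright~\cite{BHMNW} proved that if $|P|\ge 3$, then there are $2^{O(r_P(n))}$ such subsets for infinitely many $n$. Morris, Ortega and Ru\'e~\cite{MOR} proved a bound for all $n$ in the variant where copies with $\lambda<0$ are forbidden as well. They point out that their method does not immediately apply to positive copies, and they leave that case open.

The density Hales--Jewett theorem~\cite{FK2} concerns \emph{combinatorial lines} in $[k]^n$. A line consists of $k$ points, obtained by letting a non-empty set of coordinates take the common value $1,2,\ldots,k$ in turn while the other coordinates stay fixed. For $k=2$, counting line-free sets is Dedekind's problem of counting antichains, and Kleitman~\cite{Kl} showed that there are $2^{(1+o(1))\binom{n}{\lfloor n/2\rfloor}}$ of them. For $k\ge 3$ we know of no earlier bound beyond the analog of \eqref{eq:trivial}.

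\medskip
\begin{center}
{\sc 1.1 Counting subsets of arbitrary sets.}
\end{center}

The proofs in \cite{BLS,BHMNW,MOR} compare the extremal function of an interval or grid with that of smaller intervals or grids. Our first result shows that no such structure is needed in the ground set.

\begin{thm}\label{thm:AP}
For each $k\ge 3$ there exists $c=c(k)$ such that every finite set $X\sub \Z$ satisfies
\[\N_k(X)\le 2^{c\,r_k(X)}.\]
\end{thm}

For instance, $X$ may consist of the first $n$ primes or the first $n$ squares.

Theorem~\ref{thm:AP} is a special case of a result on systems of equations, in which we are also free to choose which solutions to forbid. Let $A$ be a system of homogeneous linear equations, with integer coefficients, in the coordinates of $k$ unknowns $x_1,\ldots,x_k\in\Z^d$. We say $A$ is \emph{invariant} if every constant tuple $(x,\ldots,x)$ is a solution, and we let $r_A(n)$ be the largest size of a subset of $[n]^d$ in which every solution is constant. An \emph{$A$-hypergraph} is a hypergraph on a finite subset of $\Z^d$ in which each hyperedge has the form $\{x_1,\ldots,x_k\}$ for some non-constant solution $(x_1,\ldots,x_k)$. We do not require every solution to give a hyperedge. Write $\al(H)$ for the independence number of a hypergraph $H$ and $\N(H)$ for its number of independent sets.

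\begin{thm}\label{thm:gen}
Let $A$ be an invariant system in $k\ge 3$ unknowns from $\Z^d$. Suppose that for some $\eta<1/(k-1)$,
\begin{equation}\label{eq:hyp}
r_A(n)\ge n^{d-\eta}\quad\text{for infinitely many }n.
\end{equation}
Then there exists $c=c(A)$ such that every $A$-hypergraph $H$ satisfies
\[2^{\al(H)}\le \N(H)\le 2^{c\,\al(H)}.\]
\end{thm}

Morris, Ortega and Ru\'e~\cite{MOR} proved this when $H$ consists of all non-constant solutions in $[n]^d$, under the stronger hypothesis that $r_A(n)\ge n^d\exp(-O((\log n)^{\beta}))$ for some $\beta<1$. Keeping only some of the solutions settles the case of positive copies.

\begin{thm}\label{thm:multi}
Let $P\sub \Z^d$ be finite with $|P|\ge 3$. There exists $c=c(P)$ such that, for all $n$, at most $2^{c\,r_P(n)}$ subsets of $[n]^d$ contain no positive copy of $P$.
\end{thm}

We also obtain a counting version of the density Hales--Jewett theorem. Let $c_{n,k}$ be the largest size of a subset of $[k]^n$ with no combinatorial line, and let $\N_{n,k}$ be the number of such subsets.

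\begin{thm}\label{thm:DHJ}
For each $k\ge 3$ there exists $c=c(k)$ such that, for all $n$,
\[c_{n,k}\le \log_2\N_{n,k}\le c\cdot c_{n,k}.\]
Moreover, for every $\ep>0$, the set of $n$ with $\log_2 \N_{n,k}>(1+\ep)c_{n,k}$ has logarithmic density zero.
\end{thm}

\medskip
\begin{center}
{\sc 1.2 Progression-free subsets of random sets.}
\end{center}

Let $X_p$ be the random subset of $X$ in which elements appear independently with probability $p$. We write \emph{a.a.s.} for ``with probability $1-o(1)$ as $n\to\infty$''. Kohayakawa, \L uczak and R\"odl~\cite{KLR} for $k=3$, and Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch} in general, proved that for every $\delta>0$ there exists $C=C(k,\delta)$ such that a.a.s.\ $r_k([n]_p)\le \delta pn$ when $p\ge Cn^{-1/(k-1)}$. This leaves the question of the true order of $r_k([n]_p)$. The counting results in \cite{BLS} save a power of $\log n$ when $p$ exceeds $n^{-1/(k-1)}$ by a power of $n$. We determine the order for all $p$ in terms of the function $r_k$ itself.

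\begin{thm}\label{thm:randInt}
Let $k\ge 3$, $0<p\le 1$ and $m=\lceil p^{k-1}n\rceil$. Then
\[\E[r_k([n]_p)]=\Theta\left(pn\cdot \frac{r_k(m)}{m}\right),\]
where the implicit constants depend only on $k$. If $pn\to\infty$, then $r_k([n]_p)$ a.a.s.\ has this order.
\end{thm}

Thus every upper or lower bound in Szemer\'edi's theorem transfers to random sets with only a constant factor lost in the density. Theorem~\ref{thm:randInt} again comes from a statement about arbitrary sets. Let
\[s_k(X,p)=\max\{|Y|:Y\sub X\text{ and $Y$ contains at most $p^{1-k}|Y|$ $k$-APs}\}.\]
One can find a $k$-AP-free subset of $X_p$ by fixing such a set $Y$ in advance and applying the deletion method inside $Y\cap X_p$. This is always optimal up to a constant factor.

\begin{thm}\label{thm:randGen}
For each $k\ge 3$ there exists $c=c(k)$ such that, for every finite $X\sub\Z$ and $0<p\le 1$,
\[\tfrac14\, p\, s_k(X,p)\le \E[r_k(X_p)]\le c\, p\, s_k(X,p).\]
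\end{thm}

\textbf{Notation}. Hypergraphs have finite non-empty vertex sets, and all hyperedges have size at least two. A hypergraph is an \emph{$r$-graph} if all its hyperedges have size $r$, is \emph{$k$-bounded} if they have size at most $k$, and is \emph{linear} if any two of them share at most one vertex. We write $H[Y]$ for the subhypergraph induced by $Y$, and $\Delta_i(H)$ for the maximum number of hyperedges through a set of $i$ vertices. Logarithms without a subscript are natural. A set $Z$ of positive integers has \emph{logarithmic density zero} if $\sum_{n\in Z,\,n\le x}1/n=o(\log x)$.

\section{Proof of Theorems~\ref{thm:AP}, \ref{thm:gen} and~\ref{thm:multi}}\label{sec:main}

We measure how far a set is from being independent by replacing its hyperedges with pairs. For a real number $D\ge 0$, call $Y\sub V(H)$ \emph{$D$-sparse} if there is a graph $F$ on $Y$ with at most $D|Y|$ edges such that every hyperedge of $H[Y]$ contains an edge of $F$. Let $\al_D=\al_D(H)$ be the largest size of a $D$-sparse set. This is non-decreasing in $D$, and $\al_0=\al(H)\ge 1$. Deleting one vertex from each edge of $F$ shows
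\begin{equation}\label{eq:half}
\al_{1/2}\le 2\al(H).
\end{equation}
The proof has two parts. First we show that in an $A$-hypergraph, $\al_D$ grows more slowly than $D^{1/(k-1)}$ by a power of $D$. Then we show that this growth bound alone controls the number of independent sets.

For the first part, we map the vertices at random into a small solution-free template, so that every surviving hyperedge lies over a single point of the template. Spiro and Verstra\"ete~\cite[Section 4]{SV} use this device, followed by deletion, with a Ruzsa--Szemer\'edi template; see also Foucaud, Krivelevich and Perarnau~\cite{FKP}. Arithmetic versions appear in the work of Koml\'os, Sulyok and Szemer\'edi~\cite{KSS}, Coppersmith and Winograd~\cite{CW}, and Green and Wolf~\cite{GW}.

Define a \emph{$(\sigma,Q)$-coloring} of $H$ to be a random assignment of colors to some of the vertices of $H$ such that
\begin{itemize}
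\item[(a)] each vertex is colored with probability $\sigma$,
\item[(b)] any two distinct vertices are both colored, with the same color, with probability at most $\sigma/Q$, and
\item[(c)] every hyperedge whose vertices are all colored is monochromatic.
\end{itemize}

\begin{lem}\label{lem:color}
Let $A$ be as in Theorem~\ref{thm:gen}. There exist $0<\sigma<1<Q$, depending only on $A$, such that $\sigma^{k-1}Q>1$ and every $A$-hypergraph has a $(\sigma,Q)$-coloring.
\end{lem}
\begin{proof}
Let $h\ge 2$ be an integer which is at least the sum of the absolute values of the coefficients in each equation of $A$. By \eqref{eq:hyp} we can fix an integer $Q\ge 2$ such that
\[\sigma:=\frac{r_A(Q)}{(2h^2Q)^d}\]
satisfies $\sigma^{k-1}Q>1$. Note that $\sigma<1$. Let $J\sub[Q]^d$ be a set of size $r_A(Q)$ with only constant solutions, let $M=2hQ$, and for $j\in J$ define
\[U_j=\left\{\frac{j+t}{M}:t\in[0,1/h)^d\right\}\sub(\R/\Z)^d.\]
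These boxes are disjoint and have total measure $\sigma$. Choose $\theta\in\R/\Z$ and $\xi\in(\R/\Z)^d$ uniformly and independently, let $\phi(x)=\theta x+\xi$, and give a vertex $x$ the color $j$ if $\phi(x)\in U_j$.

The point $\phi(x)$ is uniformly distributed and independent of $\theta$. In particular (a) holds. Suppose $x\ne y$, and let $z$ be a non-zero coordinate of $x-y$. If $x$ and $y$ have the same color, then $x$ is colored and $\theta z$ is within $1/(hM)$ of an integer. These two events are independent, and the second has probability $2/(hM)\le 1/Q$. This proves (b).

For (c), let $(x_1,\ldots,x_k)$ be a solution with $\phi(x_i)=(j_i+t_i)/M\in U_{j_i}$ for all $i$, and let $\Lambda=0$ be an equation of $A$. Since $A$ is invariant, the points $\phi(x_i)$ satisfy this equation modulo $1$. Hence
\[\Lambda(j_1,\ldots,j_k)+\Lambda(t_1,\ldots,t_k)\in M\Z.\]
The first term is an integer of absolute value at most $hQ$, and the second has absolute value less than $1$. So both terms are zero. It follows that $(j_1,\ldots,j_k)$ is a solution of $A$ in $J$, and therefore $j_1=\cdots=j_k$.
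\end{proof}

\begin{lem}\label{lem:growth}
Let $A$ be as in Theorem~\ref{thm:gen}. There exist $B\ge 1$ and $0<\gamma<1/(k-1)$, depending only on $A$, such that every $A$-hypergraph satisfies
\begin{equation}\label{eq:growth}
\al_{LD}\le BL^{\gamma}\al_D\quad\text{for all $L\ge1$ and $D>0$}.
\end{equation}
\end{lem}
\begin{proof}
Take $\sigma,Q$ from Lemma~\ref{lem:color} and define $\gamma$ by $\sigma=Q^{-\gamma}$, so that $0<\gamma<1/(k-1)$. Let $j\ge1$ be the least integer with $Q^j\ge 2L$. Take $j$ independent $(\sigma,Q)$-colorings. If a vertex is colored in all of them, give it the sequence of its $j$ colors, and otherwise leave it uncolored. The result is a $(\sigma^j,Q^j)$-coloring.

Let $Y$ be an $LD$-sparse set of size $\al_{LD}$, with graph $F$. Let $Y'$ be the set of colored vertices of $Y$, and let $F'$ consist of the edges of $F$ whose ends are colored with the same color. Every hyperedge of $H[Y']$ contains an edge of $F$, and by (c) this edge lies in $F'$. By (a) and (b),
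\[\E\left[|Y'|-\frac{e(F')}{D}\right]\ge \sigma^j|Y|-\frac{\sigma^j}{Q^j}\,L|Y|\ge \frac12\sigma^j|Y|.\]
In some outcome we therefore have both $e(F')\le D|Y'|$ and $|Y'|\ge \sigma^j|Y|/2$. This gives $\al_{LD}\le 2\sigma^{-j}\al_D$. As $\sigma^{-j}=Q^{j\gamma}\le(2LQ)^\gamma$, we may take $B=2(2Q)^\gamma$.
\end{proof}

For the second part, we show that a set which is somewhat larger than every sparse set contains a linear hypergraph whose average degree is comparable to its maximum degree.

\begin{lem}\label{lem:linear}
Let $H$ be $k$-bounded, let $K$ be a positive integer, and let $0<\ep\le 1$. If $Y\sub V(H)$ and $|Y|\ge(1+\ep)\al_{kK}$, then $|Y|>K$, and for some $2\le r\le k$ there is a linear $r$-graph $G\sub H[Y]$ with
\[\Delta_1(G)\le K\quad\text{and}\quad e(G)\ge \frac{\ep K|Y|}{2k^2}.\]
\end{lem}
\begin{proof}
Let $G_0$ be a maximal linear subhypergraph of $H[Y]$ with maximum degree at most $K$, and let $W$ be the set of vertices of degree exactly $K$ in $G_0$. Let $F$ be the graph on $Y\sm W$ in which two vertices are adjacent if they lie in a common hyperedge of $G_0$. By maximality, each hyperedge of $H[Y\sm W]$ either belongs to $G_0$ or shares two vertices with a hyperedge of $G_0$. In both cases it contains an edge of $F$. Since $F$ has maximum degree at most $(k-1)K$, the set $Y\sm W$ is $kK$-sparse, and so
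\[|W|\ge|Y|-\al_{kK}\ge\frac{\ep|Y|}{1+\ep}\ge\frac{\ep|Y|}{2}.\]
In particular the linear hypergraph $G_0$ has a vertex of degree $K$, which forces $|Y|>K$. Also $e(G_0)\ge K|W|/k$, and we let $G$ consist of the hyperedges of $G_0$ of the most common size.
\end{proof}

We apply to $G$ the hypergraph container lemma of Balogh, Morris and Samotij~\cite{BMS} and Saxton and Thomason~\cite{ST}, in the following form.

\begin{prop}[see \cite{BMS2}]\label{prop:container}
For each $r\ge2$ there exists $\delta_r>0$ with the following property. Let $G$ be an $r$-graph on a set $Y$ with $e(G)\ge1$, and let $b,q\le|Y|$ be positive integers such that
\[\Delta_i(G)\le\left(\frac{b}{|Y|}\right)^{i-1}\frac{e(G)}{q}\quad\text{for }1\le i\le r.\]
Then there is a map $f:2^Y\to 2^Y$ such that for every independent set $I$ of $G$ there is a set $S$ with
\[S\sub I\sub S\cup f(S),\qquad |S|\le (r-1)b,\qquad |f(S)|\le|Y|-\delta_rq.\]
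\end{prop}

We call $S$ a \emph{fingerprint}. As in the work of Morris and Saxton~\cite{MS}, and later \cite{FMS,MOR}, we apply this lemma repeatedly, with a fingerprint size that depends on the size of the current container. The inequality $\gamma<1/(k-1)$ makes the total cost a convergent geometric series. The parameters $p$ and $\ep$ below will be needed in Sections~\ref{sec:DHJ} and~\ref{sec:random}.

\begin{prop}\label{prop:main}
Let $k\ge3$, $B\ge1$, $0<\gamma<1/(k-1)$ and $0<\ep\le1$. There exists $c=c(k,B,\gamma,\ep)$ such that the following holds. Let $H$ be a $k$-bounded hypergraph satisfying \eqref{eq:growth}, let $0<p\le 1$, and set $D=2kp^{1-k}$ and $a=\al_D(H)$. Then there is a family $\cP$ of pairs $(S,C)$ of subsets of $V(H)$ such that
\begin{itemize}
\item[\rm(i)] every independent set $I$ of $H$ satisfies $S\sub I\sub S\cup C$ for some $(S,C)\in\cP$,
\item[\rm(ii)] $|S|\le cpa$ and $|C|\le(1+\ep)a+4k^2/\ep$ for all $(S,C)\in\cP$, and
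\item[\rm(iii)] $\sum_{(S,C)\in\cP}p^{|S|}\le e^{cpa}$.
\end{itemize}
\end{prop}
\begin{proof}
All constants in this proof depend only on $k,B,\gamma,\ep$. Call $Y\sub V(H)$ \emph{large} if $|Y|>(1+\ep)a+4k^2/\ep$. We begin with a single step, applied to a large set $Y$. Let $\rho=1/(\gamma(k-1))>1$, and define
\[x=\frac{|Y|}{a},\qquad u=\max\left\{1,\left(\frac{x}{2B}\right)^{\rho}\right\},\qquad \tau=\frac pu,\qquad K=\lceil\tau^{1-k}\rceil.\]
Then $kK\le 2k\tau^{1-k}=u^{k-1}D$. If $u=1$, this gives $\al_{kK}\le a$. If $u>1$, then \eqref{eq:growth} gives
\[\al_{kK}\le Bu^{\gamma(k-1)}a=\frac{xa}{2}=\frac{|Y|}{2}.\]
In both cases $|Y|\ge(1+\ep)\al_{kK}$, so Lemma~\ref{lem:linear} provides a linear $r$-graph $G$ on $Y$. It also shows $\tau|Y|>\tau K\ge1$. Set
\[b=\lceil\tau|Y|\rceil\le2\tau|Y|,\qquad q=\left\lfloor\frac{\ep|Y|}{2k^2}\right\rfloor\ge\frac{\ep|Y|}{4k^2},\]
and note that $1\le b,q\le|Y|$. We have $\Delta_1(G)\le K\le e(G)/q$, and for $2\le i\le r$,
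\[\Delta_i(G)\le1\le\tau^{k-1}K\le\left(\frac{b}{|Y|}\right)^{i-1}\frac{e(G)}q.\]
Thus Proposition~\ref{prop:container} applies. Let $f_Y$ be the resulting map, and let $\mathcal S_Y$ be the set of fingerprints of independent sets of $G$. There is a constant $0<\delta<1$ such that each $S\in\mathcal S_Y$ has $|S|\le2k\tau|Y|$ and $|f_Y(S)|\le(1-\delta)|Y|$. Since $p=u\tau$ and $u\ge1$,
\[\sum_{S\in\mathcal S_Y}p^{|S|}\le u^{2k\tau|Y|}\sum_{S\sub Y}\tau^{|S|}\le\exp\big(\tau|Y|(1+2k\log u)\big).\]
Writing $w(Y)=2k\tau|Y|(1+\log u)$, we conclude that
\begin{equation}\label{eq:step}
\max_{S\in\mathcal S_Y}|S|\le w(Y)\quad\text{and}\quad\sum_{S\in\mathcal S_Y}p^{|S|}\le e^{w(Y)}.
\end{equation}
Let $\kappa=(\rho-1)/2>0$. As $(1+\kappa)/\rho<1$, we have $(1+\log u)/u=O(u^{-(1+\kappa)/\rho})$ for $u\ge1$. This is $O(x^{-1-\kappa})$ because $u\ge(x/2B)^\rho$. Hence for some constant $c_1$,
\begin{equation}\label{eq:cost}
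w(Y)=2k\,pa\cdot\frac{x(1+\log u)}{u}\le c_1\,pa\left(\frac{a}{|Y|}\right)^{\kappa}.
\end{equation}

Now build a rooted tree whose nodes are labeled by subsets of $V(H)$, starting with $V(H)$ at the root. A node whose label $Y$ is large has one child for each fingerprint $S\in\mathcal S_Y$, and this child has label $f_Y(S)\sm S\sub Y$. All other nodes are leaves. For each leaf, put the pair $(S,C)$ in $\cP$, where $C$ is the label of the leaf and $S$ is the union of the fingerprints on the path from the root. These fingerprints are pairwise disjoint.

If $I$ is independent in $H$, then at a large node $Y$ the set $I\cap Y$ is independent in the corresponding $G$. Start at the root and always pass to the child given by the fingerprint of $I\cap Y$. The leaf we reach satisfies (i).

Let $Y_1,\ldots,Y_t$ be the large labels on a path from the root to a leaf. Then $|Y_t|>a$ and $|Y_{i+1}|\le(1-\delta)|Y_i|$, so \eqref{eq:cost} gives
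\[\sum_{i=1}^tw(Y_i)\le c_1pa\sum_{i\ge0}(1-\delta)^{\kappa i}=:cpa.\]
Together with the first bound in \eqref{eq:step}, this proves (ii). By the second bound in \eqref{eq:step} and induction on the height of the tree, the sum of $p^{|S|}$ over all leaves is at most the maximum of $\exp(\sum_iw(Y_i))$ over all such paths. This proves (iii).
\end{proof}

{\bf Proof of Theorem~\ref{thm:gen}.} The lower bound is trivial. By Lemma~\ref{lem:growth}, we can apply Proposition~\ref{prop:main} with $p=\ep=1$ to obtain
\[\N(H)\le\sum_{(S,C)\in\cP}2^{|C|}\le e^{ca}\,2^{2a+4k^2},\]
where $a=\al_{2k}\ge1$. By \eqref{eq:growth} and \eqref{eq:half} we have $a\le B(4k)^\gamma\al_{1/2}\le2B(4k)^\gamma\al(H)$, and the upper bound follows. \hfill$\blacksquare$

\medskip

To verify \eqref{eq:hyp} in our applications we use Behrend's construction.

\begin{prop}[\cite{Beh}; see also \cite{R}]\label{prop:Behrend}
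For fixed positive integers $s,t$, there is a subset of $[n]$ of size $n\exp(-O(\sqrt{\log n}))$ in which every solution of $sx+tz=(s+t)y$ is constant. In particular $r_k(n)\ge r_3(n)=n^{1-o(1)}$.
\end{prop}

{\bf Proof of Theorem~\ref{thm:AP}.} Let $A_k$ be the system $x_i-2x_{i+1}+x_{i+2}=0$ for $1\le i\le k-2$, with $d=1$. Its non-constant solutions are the $k$-APs, and it satisfies \eqref{eq:hyp} by Proposition~\ref{prop:Behrend}. Apply Theorem~\ref{thm:gen} to the hypergraph of $k$-APs in $X$. \hfill$\blacksquare$

\medskip

{\bf Proof of Theorem~\ref{thm:multi}.} Write $P=\{v_1,\ldots,v_k\}$. The tuples $(b+\lambda v_1,\ldots,b+\lambda v_k)$ with $b\in\R^d$ and $\lambda\in\R$ form a rational subspace of $\R^{kd}$ which contains the constant tuples. They are therefore the real solutions of an invariant system $A$. The positive copies of $P$ in $[n]^d$ form an $A$-hypergraph with independence number $r_P(n)$, so it suffices to check \eqref{eq:hyp}.

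Fix a linear form $\pi$ on $\R^d$ with integer coefficients which is injective on $P$. Order $P$ so that the integers $t_i=\pi(v_i)$ increase. If $(x_1,\ldots,x_k)$ is a non-constant solution of $A$, then the numbers $y_i=\pi(x_i)$ are distinct and
\begin{equation}\label{eq:convex}
(t_3-t_2)y_1+(t_2-t_1)y_3=(t_3-t_1)y_2.
\end{equation}
By Proposition~\ref{prop:Behrend}, some $J\sub[n]$ of size $n^{1-o(1)}$ has only constant solutions to \eqref{eq:convex}. So for each $z\in\Z$, the set $\{x\in[n]^d:\pi(x)\in J+z\}$ has only constant solutions to $A$. Only $O(n)$ of these sets are non-empty, and each point of $[n]^d$ lies in exactly $|J|$ of them. Hence one of them has size $n^{d-o(1)}$, as required. \hfill$\blacksquare$

\section{Proof of Theorem~\ref{thm:DHJ}}\label{sec:DHJ}

Let $H_n$ be the $k$-graph of combinatorial lines in $[k]^n$. The map $x\mapsto\sum_ix_i(k+1)^i$ is injective on $[k]^n$ and takes lines to $k$-APs. Thus $H_n$ is isomorphic to an $A_k$-hypergraph, and Theorem~\ref{thm:gen} gives the first assertion of Theorem~\ref{thm:DHJ}.

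For the second assertion we compare $[k]^n$ with a cube of smaller dimension. Let $\mu_n=c_{n,k}/k^n$, with $\mu_0=1$. Partitioning $[k]^{n+1}$ into $k$ copies of $[k]^n$ shows that $\mu_n$ is non-increasing.

\begin{lem}\label{lem:cube}
For all $D>0$ and integers $1\le t\le n$, we have $(1-Dt/n)\,\al_D(H_n)\le\mu_tk^n$.
\end{lem}
\begin{proof}
Let $Y$ be $D$-sparse. Two points lie on at most one line, so $Y$ contains at most $D|Y|$ lines. Choose a uniformly random set of $t$ coordinates to be free, and give the other coordinates independent uniform values in $[k]$. This defines a random subcube $Z$, which is a copy of $[k]^t$. A given point lies in $Z$ with probability $k^{t-n}$. A line lies in $Z$ only if its first varying coordinate is free and its first point lies in $Z$, and this has probability $(t/n)k^{t-n}$. Deleting one point from each line in $Y\cap Z$ and taking expectations gives
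\[c_{t,k}\ge k^{t-n}|Y|\,(1-Dt/n).\qedhere\]
\end{proof}

\begin{lem}\label{lem:sharp}
For every $0<\ep\le1/2$ there is an integer $M=M(k,\ep)\ge1$ such that, for all $n\ge M$,
\[\log_2\N_{n,k}\le\frac{1+2\ep}{1-\ep}\,\mu_{\lfloor n/M\rfloor}k^n+\frac{4k^2}{\ep}.\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:growth}, Proposition~\ref{prop:main} applies to $H_n$ with a constant $c=c(k,\ep)$ that does not depend on $p$ or $n$. Fix $p$ so small that $cp(1+\log(1/p))\le\ep\log2$, and let $D$, $a$ and $\cP$ be as in that proposition. By (ii) and (iii),
\[|\cP|\le p^{-cpa}e^{cpa}\le2^{\ep a}.\]
So (i) and (ii) give $\log_2\N_{n,k}\le(1+2\ep)a+4k^2/\ep$. Now take $M=\lceil D/\ep\rceil$ and bound $a$ using Lemma~\ref{lem:cube} with $t=\lfloor n/M\rfloor$.
\end{proof}

It remains to show that $\mu_{\lfloor n/M\rfloor}$ is close to $\mu_n$ for most $n$. Similar comparisons of scales are used for $r_k(n)$ in \cite{BLS,MOR}. We need the bound $\mu_n\ge n^{-o(1)}$, which is due to Polymath~\cite{P} and can be seen as follows. The map $x\mapsto\sum_ix_i$ takes lines to $k$-APs in $[kn]$. Let $J\sub[kn]$ be a largest $k$-AP-free set. The preimages of the sets $J+z$ with $|z|<kn$ are line-free, and they cover each point exactly $|J|$ times. Hence $\mu_n\ge r_k(kn)/(2kn)=n^{-o(1)}$.

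Let $g(n)=\log(1/\mu_n)$, so that $g$ is non-decreasing, $g(0)=0$ and $g(n)=o(\log n)$. For an integer $j\ge1$, the condition $\lfloor n/M\rfloor<j\le n$ is equivalent to $j\le n<Mj$. Therefore, for fixed $M$ and integers $x\to\infty$,
\[\sum_{n=1}^x\frac{g(n)-g(\lfloor n/M\rfloor)}{n}\le\sum_{j=1}^x\big(g(j)-g(j-1)\big)\sum_{j\le n<Mj}\frac1n\le(1+\log M)\,g(x)=o(\log x).\]
Every term on the left is non-negative, so the set of $n$ with $\mu_{\lfloor n/M\rfloor}>(1+\ep)\mu_n$ has logarithmic density zero. For all other $n\ge M$, Lemma~\ref{lem:sharp} gives
\[\log_2\N_{n,k}\le\frac{(1+2\ep)(1+\ep)}{1-\ep}\,c_{n,k}+\frac{4k^2}{\ep}.\]
Since $c_{n,k}\to\infty$ and $\ep$ can be taken arbitrarily small, Theorem~\ref{thm:DHJ} follows. \hfill$\blacksquare$

\section{Proof of Theorems~\ref{thm:randInt} and~\ref{thm:randGen}}\label{sec:random}

In this section all implicit constants depend only on $k$.

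\medskip

{\bf Proof of the lower bound in Theorem~\ref{thm:randGen}.} Let $Y\sub X$ attain the maximum $s=s_k(X,p)$. Keep each element of $Y\cap X_p$ independently with probability $1/2$, and then delete one element from each remaining $k$-AP. This shows
\[\E[r_k(X_p)]\ge\frac p2\,s-\left(\frac p2\right)^kp^{1-k}s\ge\frac{ps}{4}.\tag*{$\blacksquare$}\]

{\bf Proof of the upper bound in Theorem~\ref{thm:randGen}.} Let $H$ be the hypergraph of $k$-APs in $X$. By Lemma~\ref{lem:growth} we can apply Proposition~\ref{prop:main} to $H$, with the given $p$ and with $\ep=1$. Two integers lie in at most $k^2$ $k$-APs, so a $(p^{1-k}/k^2)$-sparse set $Y$ contains at most $p^{1-k}|Y|$ $k$-APs. By \eqref{eq:growth},
\[a=\al_{2kp^{1-k}}\le B(2k^3)^\gamma\,\al_{p^{1-k}/k^2}=O(s_k(X,p)).\]
Summing over the independent sets $I$ of $H$, and using (i)--(iii) and $a\ge1$, we find
\[\E[\N_k(X_p)]=\sum_Ip^{|I|}\le\sum_{(S,C)\in\cP}p^{|S|}(1+p)^{|C|}\le e^{cpa}e^{p(2a+4k^2)}=e^{O(pa)}.\]
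Since $2^{r_k(X_p)}\le\N_k(X_p)$, Jensen's inequality gives
\[\E[r_k(X_p)]\le\log_2\E[\N_k(X_p)]=O(p\,s_k(X,p)).\tag*{$\blacksquare$}\]

To deduce Theorem~\ref{thm:randInt} we estimate $s_k([n],p)$. The upper bound below is a form of the averaging argument of Varnavides~\cite{V}.

\begin{lem}\label{lem:interval}
If $0<p\le1$ and $m=\lceil p^{k-1}n\rceil$, then
\[\frac n4\cdot\frac{r_k(m)}{m}\le s_k([n],p)\le16n\cdot\frac{r_k(m)}m.\]
\end{lem}
\begin{proof}
Write $D=p^{1-k}$, so that $m=\lceil n/D\rceil\le n$. Let $J\sub[m]$ be a largest $k$-AP-free set. If $m>n/2$, then $J$ itself gives the lower bound. Otherwise let $\ell=\lfloor n/(2m)\rfloor\ge n/(4m)$ and
\[Y=\{2\ell(j-1)+i:j\in J,\ i\in[\ell]\}\sub[n].\]
Consider a $k$-AP in $Y$. The second differences of its values of $i$ are multiples of $2\ell$ and have absolute value less than $2\ell$, so they vanish. Hence its values of $j$ form an arithmetic progression, which must be constant. Thus $Y$ contains at most $\ell|Y|\le D|Y|$ $k$-APs, and $|Y|=\ell\,r_k(m)$ gives the lower bound.

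The upper bound is trivial if $m=1$, so assume $m\ge2$. Then $m\le2n/D$. Let $Y\sub[n]$ contain at most $D|Y|$ $k$-APs. Choose a prime $q$ with $4n<q\le8n$, and regard $Y$ as a subset of $\Z_q$. As $q>2n$, a sequence in $Y$ which is an arithmetic progression modulo $q$ is also one in $\Z$. So there are at most $2D|Y|$ such non-constant sequences of length $k$.

Choose $x\in\Z_q$ and $y\in\Z_q\sm\{0\}$ uniformly and independently, and let $J'=\{j\in[m]:x+jy\in Y\}$. Then $\E|J'|=m|Y|/q$. There are at most $m^2/2$ $k$-APs in $[m]$, and each is mapped to a uniformly random one of the $q(q-1)$ non-constant progressions of length $k$ in $\Z_q$. The expected number of $k$-APs in $J'$ is therefore at most
\[\frac{m^2}{2}\cdot\frac{2D|Y|}{q(q-1)}=\frac{m|Y|}{q}\cdot\frac{mD}{q-1}\le\frac{m|Y|}{2q}.\]
Deleting one element from each of them gives $r_k(m)\ge m|Y|/(2q)\ge m|Y|/(16n)$.
\end{proof}

{\bf Proof of Theorem~\ref{thm:randInt}.} Let $R=r_k([n]_p)$. The estimate for $\E[R]$ follows from Theorem~\ref{thm:randGen} and Lemma~\ref{lem:interval}.

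For $v\in[n]$, let $R_v=r_k([n]_p\sm\{v\})$. Then $R-R_v\in\{0,1\}$, and $R-R_v=1$ only if $v$ belongs to every largest $k$-AP-free subset of $[n]_p$. By the Efron--Stein inequality (see \cite[Chapter 3]{BLM}),
\[\mathrm{Var}(R)\le\sum_v\E[(R-R_v)^2]\le\E[R].\]
If $pn\to\infty$, then eventually $m\le2pn$. Since $r_k(m)=\Omega(\sqrt m)$ by Proposition~\ref{prop:Behrend}, we get $\E[R]=\Omega(\sqrt{pn})\to\infty$. Chebyshev's inequality now shows that a.a.s.\ $R=(1+o(1))\E[R]$. \hfill$\blacksquare$

\section{Concluding remarks}

$\bullet$ The constant in Theorem~\ref{thm:AP} cannot be replaced by $1+o(1)$. If $X$ is a union of $t$ disjoint $k$-APs, placed so that it contains no other $k$-AP, then $r_k(X)=(k-1)t$ and $\N_k(X)=(2^k-1)^t$. In particular, our results do not decide the question of Cameron and Erd\H{o}s for every $n$, and a positive answer to it must use something special about intervals.

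\begin{problem}
Determine the smallest $c(k)$ for which Theorem~\ref{thm:AP} holds.
\end{problem}

$\bullet$ Theorem~\ref{thm:gen} is false without some hypothesis on $A$. Consider the Sidon equation $x_1+x_2=x_3+x_4$, and forbid the solutions with $\{x_1,x_2\}\ne\{x_3,x_4\}$ in $X=[n]_p$, where $p=n^{-1/2}$. Kohayakawa, Lee, R\"odl and Samotij~\cite{KLRS} showed that a.a.s.\ the largest Sidon subset of $X$ has size $O((n\log n)^{1/3})$. With probability bounded away from zero, $X$ also has $\Theta(\sqrt n)$ elements, $O(n)$ forbidden sets of size four, and $O(\sqrt n)$ forbidden sets of size three. Let $t=\lfloor\ep n^{1/3}\rfloor$ for a small constant $\ep>0$. By the deletion method, at least half of the $2t$-subsets of such an $X$ contain a Sidon set of size $t$. So the number of Sidon subsets of $X$ is at least
\[\frac12\binom{|X|}{2t}\binom{|X|}{t}^{-1}=2^{\Omega(n^{1/3}\log n)}.\]

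\begin{problem}
Characterize the invariant systems $A$ for which the conclusion of Theorem~\ref{thm:gen} holds.
\end{problem}

$\bullet$ By Lemma~\ref{lem:sharp}, the exceptional values of $n$ in Theorem~\ref{thm:DHJ} could be removed if one knew that $\mu_{2n}/\mu_n\to1$. This would extend Kleitman's theorem in full to every alphabet.

\begin{problem}
Let $k\ge3$. Is $\log_2\N_{n,k}=(1+o(1))c_{n,k}$ as $n\to\infty$?
\end{problem}

\end{document}
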